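\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\Lc}{\mathcal L}
\newcommand{\B}{\mathcal B}
\newcommand{\dv}{\operatorname{div}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\title{Symmetrization and uniqueness for porous medium flows with a general nonlocal pressure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a mass concentration comparison for the nonlinear equation $u_t=\dv(u\nabla p)$, $-\Delta p=\Lc u$, in $\R^N$, $N\ge2$. The nonlocal operator $\Lc$ has a measurable symmetric kernel, comparable to a general radially nonincreasing L\'evy kernel. For $\Lc=(-\Delta)^{1-s}$ this is the Caffarelli--V\'azquez porous medium equation with fractional pressure, which has no pointwise comparison principle. The comparison applies to every bounded weak solution of finite energy.

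We deduce that bounded radially nonincreasing data with a logarithmic moment have exactly one weak solution of the symmetric equation, with no symmetry or smoothness assumed of the competitors. For the fractional pressure we obtain the best constants in all the $L^1$--$L^q$ smoothing effects, the sharp lower bound for the measure of the support, and the uniqueness of the fundamental solution.
\end{abstract}

\section{Introduction}

This paper extends symmetrization for general nonlocal operators from linear problems to a nonlinear degenerate diffusion, and uses it to obtain sharp estimates and uniqueness.

Let $N\ge2$. Let $J\not\equiv0$ be a nonnegative, radially nonincreasing function on $\R^N$, and let $K$ be a measurable kernel. We assume that, for some $\Lambda\ge1$,
\begin{align}
&\int_{\R^N}J(h)\min\{|h|^2,1\}\,dh<\infty,\qquad\text{and}\quad \int_{|h|>1}J(h)\log|h|\,dh<\infty\ \text{ if }N=2,\label{A1}\\
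&K(x,y)=K(y,x),\label{A2}\\
&J(x-y)\le K(x,y)\le\Lambda J(x-y).\label{A3}
\end{align}
The corresponding operators, understood in the weak sense, are
\[
\Lc f(x)=\mathrm{P.V.}\!\int_{\R^N}K(x,y)(f(x)-f(y))\,dy,\qquad
\Lc^\sharp f(x)=\mathrm{P.V.}\!\int_{\R^N}J(x-y)(f(x)-f(y))\,dy .
\]
We compare the nonnegative solutions of
\begin{equation}\label{P}
\begin{cases}
u_t=\dv(u\nabla p),\qquad -\Delta p=\Lc u&\text{in }\R^N\times(0,\infty),\\
u(\cdot,0)=u_0&\text{in }\R^N,
\end{cases}
\end{equation}
with those of the symmetrized problem
\begin{equation}\label{Ps}
\begin{cases}
v_t=\dv(v\nabla p),\qquad -\Delta p=\Lc^\sharp v&\text{in }\R^N\times(0,\infty),\\
v(\cdot,0)=v_0&\text{in }\R^N.
\end{cases}
\end{equation}
The main example is $\Lc=\Lc^\sharp=(-\Delta)^\sigma$ with $0<\sigma<1$. Both equations then become the porous medium equation with fractional pressure of Caffarelli and V\'azquez \cite{CV1},
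\begin{equation}\label{CV}
u_t=\dv\big(u\nabla(-\Delta)^{-s}u\big),\qquad s=1-\sigma .
\end{equation}
By a weak solution we mean a bounded, integrable distributional solution of finite energy (Definition \ref{def}). The solutions constructed in \cite{CV1} belong to this class.

Let $f^\sharp$ be the Schwarz rearrangement of $f$, and set
\[
d(f,g)=\sup_{r\ge0}\int_{B_r}(f^\sharp-g^\sharp)\,dx\ \ge0 .
\]
We write $f\prec g$ when $d(f,g)=0$. Our main result is the following.

\begin{theorem}\label{T1}
Assume \eqref{A1}. Let $v_0\in L^1(\R^N)\cap L^\infty(\R^N)$ be nonnegative and radially nonincreasing, with $\int v_0\log(1+|x|^2)\,dx<\infty$. Then \eqref{Ps} has a radially nonincreasing weak solution $v$ with the following property. For every kernel $K$ satisfying \eqref{A2}--\eqref{A3} and every weak solution $u$ of \eqref{P},
\begin{equation}\label{contraction}
d\big(u(t),v(t)\big)\le d(u_0,v_0)\qquad\forall t\ge0 .
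\end{equation}
In particular, if $u_0\prec v_0$, for instance if $v_0=u_0^\sharp$, then
\begin{equation}\label{comparison}
\int_{B_r}u^\sharp(x,t)\,dx\le\int_{B_r}v(x,t)\,dx\qquad\forall r>0,\ \forall t\ge0 .
\end{equation}
\end{theorem}

Theorem \ref{T1} does not presuppose uniqueness for either problem. In fact it implies a uniqueness theorem.

\begin{theorem}\label{T2}
Let $v_0$ and $v$ be as in Theorem \ref{T1}. Then $v$ is the only weak solution of \eqref{Ps}.

More generally, let $u$ be a weak solution of \eqref{P} with $K(x,y)=J(x-y)$, $u_0\prec v_0$ and $\int u_0\,dx=\int v_0\,dx$. Then
\begin{equation}\label{Lyap}
\mathcal D(t)=\int_0^\infty 2r\int_{B_r}\big(v(x,t)-u(x,t)\big)\,dx\,dr\ \in[0,\infty]
\end{equation}
is nonincreasing in $t$, and $\mathcal D(t)=0$ only if $u(t)=v(t)$.
\end{theorem}

When the second moments are finite, $\mathcal D(t)=\int|x|^2(u-v)\,dx$.

For the fractional pressure the most concentrated solution is explicit. Put
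\[
\gamma=\frac{4^\sigma\,\Gamma(1+\sigma)\,\Gamma(\frac N2+1+\sigma)}{\Gamma(\frac N2+1)},\qquad
\iota=\frac{\pi^{N/2}\,\Gamma(1+\sigma)}{\Gamma(\frac N2+1+\sigma)} .
\]
The Barenblatt solution of \eqref{CV} with mass $M>0$ is (see \cite{BIK,CV2})
\begin{equation}\label{Bar}
\B_M(x,t)=\frac1{\gamma t}\big(R(t)^2-|x|^2\big)_+^\sigma,\qquad
R(t)=\Big(\frac{\gamma Mt}{\iota}\Big)^{\frac1{N+2\sigma}} .
\end{equation}
The next statement involves no initial datum, so it also covers solutions issuing from measures.

\begin{theorem}\label{T3}
Let $J$ be the kernel of $(-\Delta)^\sigma$, $0<\sigma<1$, and let $K$ satisfy \eqref{A2}--\eqref{A3}. Let $u$ be a weak solution of the equation in \eqref{P} for positive times, with mass $M>0$.
\begin{itemize}
\item[(i)] For every $t>0$ we have $u(t)\prec\B_M(t)$. Consequently $\|u(t)\|_{L^q}\le\|\B_M(t)\|_{L^q}$ for $1\le q\le\infty$, and
\begin{equation}\label{sharp}
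\|u(t)\|_{L^\infty}\le\Big(\frac M\iota\Big)^{\frac{2\sigma}{N+2\sigma}}(\gamma t)^{-\frac N{N+2\sigma}},\qquad
|\{u(t)>0\}|\ge|B_{R(t)}| .
\end{equation}
All these bounds are attained by $\B_M$.
\item[(ii)] If $\Lc=(-\Delta)^\sigma$ and $u(t)\to M\delta_0$ in the sense of distributions as $t\to0^+$, then $u=\B_M$.
\end{itemize}
\end{theorem}

\noindent{\sc What is new in the paper.}
To our knowledge, Theorem \ref{T1} is the first symmetrization theorem for \eqref{CV} in dimension $N\ge2$. Theorem \ref{T2} appears to be the first uniqueness result for its weak solutions in these dimensions that allows discontinuous data, such as the characteristic function of a ball. The constants in Theorem \ref{T3} do not depend on $\Lambda$.

The comparison rests on the following observation. The density is constant on the boundary of a superlevel set, so the divergence theorem formally gives
\begin{equation}\label{formal}
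\frac d{dt}\int_{\R^N}(u-k)_+\,dx=-k\int_{\{u>k\}}\Lc u\,dx\qquad(k>0).
\end{equation}
Thus, at a fixed level $k$, the nonlinearity only contributes a positive factor in front of the flux of the \emph{linear} operator $\Lc$. We therefore run the maximum principle in the variable $k$, and not in the radius.

Three further points are needed. First, \eqref{formal} must be proved for all weak solutions. This requires a commutator estimate that is critical for every $J$. Second, the radial solution is not known to be regular enough to serve as a barrier. We compare instead with radial solutions for bounded kernels below $J$, which we construct along characteristics. Third, for uniqueness we show that being less concentrated forces $u$ to have a larger second moment than $v$, whereas the Riesz inequality makes this moment grow more slowly.

\medskip
\noindent{\sc Comments on earlier results.}
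Symmetrization estimates for elliptic equations go back to Talenti \cite{Ta}. For the classical porous medium equation, which corresponds to $\sigma=1$, the concentration comparison and the extremality of the Barenblatt solution are due to V\'azquez \cite{Va82,Va05}.

A direct approach to the fractional Laplacian was found by Ferone and Volzone \cite{FV}. Ferone, Piscitelli and Volzone \cite{FPV} extended it to linear elliptic and parabolic problems with general kernels, and their paper is our starting point. Parts (ii) and (iii) of Lemma \ref{flux} below are the two steps of their proof, in the easier case of an integrable kernel. They propose nonlinear diffusions of porous medium type as a next application, in the form $u_t+\Lc\phi(u)=0$. For that model, however, V\'azquez and Volzone \cite{VV} found that the comparison fails when $\Lc=(-\Delta)^\sigma$ and $\phi(u)=u^m$ with $m>1$. Theorem \ref{T1} shows that the classical theory survives in full for the other standard nonlocal version of the porous medium equation.

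For \eqref{CV}, existence and finite propagation were proved in \cite{CV1}, where it is also shown that pointwise comparison fails in general. Smoothing effects with the correct exponents are in \cite{CSV,BIK,LMS}, but as far as we know the best constants had not been identified. Uniqueness is known in dimension one, where the equation can be integrated \cite{BKM}. In higher dimensions there are weak--strong uniqueness results, which require a Lipschitz velocity field \cite{Du,Se}.

Mass comparison and rearrangement have been used for attractive drifts by D\'iaz and Nagai \cite{DN} and by Kim and Yao \cite{KY}, and for Coulomb repulsion by Chodron de Courcel and Elbar \cite{CE}. Our Lagrangian construction is modelled on the radial solutions for the Newtonian kernel \cite{BLL}. The commutator argument follows the pattern of \cite{DL,CET}. The idea of deducing uniqueness from symmetrization and a second moment is due to Gallagher, Gallay and Lions \cite{GGL}, who applied it to the planar Navier--Stokes equation with a Dirac mass as initial vorticity. In their case the second moment is known explicitly, while here it has to be estimated through the comparison itself.

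\medskip
\noindent{\sc Applications and limits of the results.}
Assumptions \eqref{A1}--\eqref{A3} allow rough kernels comparable to $|x-y|^{-N-2\sigma}$, sums of fractional Laplacians, tempered kernels and integrable kernels. No scaling property is used in Theorems \ref{T1} and \ref{T2}. A sharp estimate for the free boundary of radial solutions is given in Remark \ref{fb}.

We do not settle uniqueness for \eqref{CV} with general nonsymmetric data. We prove existence only for \eqref{Ps}, so for kernels that depend on $x$ our results are a priori estimates.

\medskip
\noindent{\sc Plan of the paper.}
Section \ref{S2} contains the definitions, the rigorous form of \eqref{formal} and the maximum principle for the flux. Theorem \ref{T1} is proved in Section \ref{S3}, Theorem \ref{T2} in Section \ref{S4}, and Theorem \ref{T3} in Section \ref{S5}.

\section{Notation and Preliminaries}\label{S2}

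We write $B_r$ for the ball of radius $r$ centred at the origin, $B^a$ for the centred ball of measure $a$, and $\omega_N=|B_1|$. Integrals without a domain are over $\R^N$. We denote by $d\theta$ the uniform probability measure on $S^{N-1}$. The Fourier transform is normalized to be unitary.

\subsection{Rearrangements}

For a nonnegative $f\in L^1(\R^N)$ and $a,k\ge0$, put
\[
\mu_f(k)=|\{f>k\}|,\qquad U_f(a)=\int_{B^a}f^\sharp\,dx,\qquad \Theta_f(k)=\int(f-k)_+\,dx .
\]
The function $U_f$ is concave, and $\int_Ef\,dx\le U_f(|E|)$. The function $\Theta_f$ is convex. At $k>0$ its left derivative is $-|\{f\ge k\}|$ and its right derivative is $-\mu_f(k)$. The two functions are conjugate:
\begin{equation}\label{leg}
\Theta_f(k)=\sup_{a\ge0}\big(U_f(a)-ka\big),\qquad U_f(a)=\inf_{k\ge0}\big(\Theta_f(k)+ka\big).
\end{equation}
For $k>0$ the supremum is attained at $a=\mu_f(k)$. It follows from \eqref{leg} that
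\begin{equation}\label{dual}
d(f,g)=\sup_{a\ge0}\big(U_f(a)-U_g(a)\big)=\sup_{k\ge0}\big(\Theta_f(k)-\Theta_g(k)\big).
\end{equation}
By \eqref{dual} and the layer cake formula, $f\prec g$ implies
\begin{equation}\label{cons}
\|f\|_q\le\|g\|_q\quad(1\le q\le\infty),\qquad \int f^\sharp\varphi\,dx\le\int g^\sharp\varphi\,dx
\end{equation}
for every nonnegative, radially nonincreasing $\varphi$.

We shall use three standard facts (see \cite[Chapter 3]{LL}). The map $f\mapsto f^\sharp$ is a contraction in $L^1$. The convolution of two nonnegative, radially nonincreasing functions is radially nonincreasing. Finally, nonnegative functions vanishing at infinity satisfy the Riesz inequality
\begin{equation}\label{riesz}
\iint f(x)\,W(x-y)\,g(y)\,dy\,dx\le\iint f^\sharp(x)\,W^\sharp(x-y)\,g^\sharp(y)\,dy\,dx .
\end{equation}

\subsection{The nonlocal problems}

Set
\[
\E_K(f,g)=\frac12\iint K(x,y)\,(f(x)-f(y))\,(g(x)-g(y))\,dy\,dx,\qquad \E_K(f)=\E_K(f,f).
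\]
We write $\E_J$ for the form with kernel $J(x-y)$, and $H_J=\{f\in L^2:\E_J(f)<\infty\}$. Then $\E_J(f)=\int\psi|\hat f|^2d\xi$, where
\[
\psi(\xi)=\int(1-\cos\xi\cdot h)\,J(h)\,dh .
\]
We also use the function $\bar\psi(\rho)=\int\min\{1,\rho^2|h|^2\}J(h)\,dh$, defined for $\rho\ge0$.

\begin{lemma}\label{symbol}
We have $c_N\bar\psi(|\xi|)\le\psi(\xi)\le2\bar\psi(|\xi|)$ with $c_N>0$, and
\begin{equation}\label{low}
\psi/|\xi|^2\in L^1(B_1)\cap L^\infty(\R^N\setminus B_1).
\end{equation}
Moreover $\bar\psi(\lambda)/\lambda^2\to0$ as $\lambda\to\infty$, and for all $\rho,\lambda>0$
\begin{equation}\label{two}
\bar\psi(\lambda)\min\Big\{1,\frac{\rho^2}{\lambda^2}\Big\}\le\bar\psi(\rho),\qquad
\frac{\bar\psi(\rho)}{\rho^2}\min\Big\{1,\frac{\rho^2}{\lambda^2}\Big\}\le\frac{\bar\psi(\lambda)}{\lambda^2}.
\end{equation}
\end{lemma}

\begin{proof}
The upper bound for $\psi$ is clear. The lower bound holds because $J$ is radial and, for $N\ge2$,
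\[
\int_{S^{N-1}}(1-\cos t\theta_1)\,d\theta\ge c_N\min\{1,t^2\}.
\]
The function $\bar\psi$ is nondecreasing. The function $\bar\psi(\rho)/\rho^2=\int\min\{\rho^{-2},|h|^2\}J\,dh$ is nonincreasing and tends to $0$ at infinity. These two facts give \eqref{two}, and also \eqref{low} except for the integrability on $B_1$ when $N=2$. That case follows from \eqref{A1} and
\[
\int_0^1\min\{1,\rho^2|h|^2\}\,\frac{d\rho}\rho\le\frac12\min\{1,|h|^2\}+\log_+|h| .\qedhere
\]
\end{proof}

Let $f\in H_J$. By \eqref{A3} we have $|\E_K(f,g)|\le\Lambda\E_J(f)^{1/2}\|\psi^{1/2}\hat g\|_2$. Hence there is a unique $\ell\in L^2$, depending linearly on $f$, such that
\[
\E_K(f,g)=\int\ell\,\psi^{1/2}\,\overline{\hat g}\,d\xi\quad\forall g\in H_J,\qquad \|\ell\|_2\le\Lambda\E_J(f)^{1/2}.
\]
If $K(x,y)=J(x-y)$, then $\ell=\psi^{1/2}\hat f$. We define the \emph{velocity} $b=b[f]=-\nabla p$ by
\begin{equation}\label{vel}
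\hat b=-i\xi\,|\xi|^{-2}\,\psi^{1/2}\ell .
\end{equation}
By \eqref{low}, $\hat b$ is integrable on $B_1$ and square integrable outside $B_1$. Therefore
\begin{equation}\label{bbound}
\|b[f]\|_{L^2+L^\infty}\le C\E_J(f)^{1/2},\qquad \int b[f]\cdot\nabla g\,dx=-\E_K(f,g)\quad\forall g\in W^{1,1}\cap H^1 .
\end{equation}
The constant $C$ depends only on $N$, $\Lambda$ and upper bounds for the two norms in \eqref{low}. In the case of \eqref{CV}, $b[f]=-\nabla(-\Delta)^{-s}f$.

\begin{definition}\label{def}
Let $0\le u_0\in L^1\cap L^\infty$. A nonnegative function $u$ is a \emph{weak solution} of \eqref{P} if
\[
u\in L^\infty(0,T;L^1\cap L^\infty)\cap L^2(0,T;H_J)\qquad\text{for every }T>0
\]
and
\[
\int_0^\infty\!\!\int u\,\big(\varphi_t+b[u]\cdot\nabla\varphi\big)\,dx\,dt+\int u_0\,\varphi(\cdot,0)\,dx=0\qquad\forall\varphi\in C_c^\infty(\R^N\times[0,\infty)).
\]
Problem \eqref{Ps} is the case $K(x,y)=J(x-y)$. We say that $u$ is a weak solution \emph{for positive times} if, for every $\tau>0$, $u(\cdot,\tau+\cdot)$ is a weak solution with datum $u(\cdot,\tau)$.
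\end{definition}

By \eqref{bbound}, the flux $u\,b[u]$ belongs to $L^2(0,T;L^1\cap L^2)$. Hence $u$ has a representative that is weakly continuous from $[0,\infty)$ into $L^2$, with $u(0)=u_0$. We always use this representative.

We call a kernel $J_0\not\equiv0$ \emph{regular} if it is nonnegative, radially nonincreasing, Lipschitz and compactly supported. Such a kernel satisfies \eqref{A1}, and $H_{J_0}=L^2$. Its operator is
\[
\Lc_0f=c_0f-J_0*f,\qquad c_0=\int J_0\,dx .
\]
For $f\in L^1\cap L^\infty$, its velocity is $\mathcal N*\Lc_0f$, where $\mathcal N(x)=x/(N\omega_N|x|^N)$. We recall Newton's theorem: for radial $g\in L^1\cap L^\infty$,
\begin{equation}\label{newton}
(\mathcal N*g)(x)=\mathcal N(x)\int_{B_{|x|}}g\,dy .
\end{equation}
Every $J$ as in \eqref{A1} is the a.e.\ limit of an increasing sequence of regular kernels $J_n$. Indeed, if $\mathsf j$ is the radial profile of $J$, one can take, for large $n$, the profiles
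\[
r\mapsto\inf_{\delta\ge0}\big\{\min\{\mathsf j(r+\delta),n\}\,\chi_{[0,n)}(r+\delta)+n\delta\big\}.
\]

\subsection{A chain rule and a coarea formula}

The flux of $\Lc f$ through the level $k>0$ is
\[
Q_K(f,k)=\int_{\{f>k\}}\int_{\{f\le k\}}K(x,y)\,(f(x)-f(y))\,dy\,dx\ \in[0,\infty].
\]
The next proposition is the rigorous form of \eqref{formal}.

\begin{proposition}\label{chain}
Let $u$ be a weak solution of \eqref{P}. Then $u\in C([0,\infty);L^1)$, its mass is constant, and $\|u(t)\|_\infty\le\|u_0\|_\infty$. Moreover, for every nonnegative $\zeta\in C_c(0,\infty)$ and all $0\le t_1<t_2$,
\begin{equation}\label{level}
\int_0^\infty\zeta(k)\big(\Theta_{u(t_2)}(k)-\Theta_{u(t_1)}(k)\big)\,dk=-\int_{t_1}^{t_2}\!\!\int_0^\infty k\,\zeta(k)\,Q_K(u(t),k)\,dk\,dt .
\end{equation}
\end{proposition}

\begin{proof}
Let $\Phi\in C^2([0,\infty))$ satisfy $\Phi(0)=\Phi'(0)=0$, and put $\Psi(z)=z\Phi'(z)-\Phi(z)$, so that $\Psi'(z)=z\Phi''(z)$. We first prove that
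\begin{equation}\label{Phi}
\int\Phi(u(t_2))\,dx-\int\Phi(u(t_1))\,dx=-\int_{t_1}^{t_2}\E_K\big(u,\Psi(u)\big)\,dt .
\end{equation}
Let $\eta_\varepsilon$ be a standard radial mollifier supported in $B_\varepsilon$, and denote convolution with it by the subscript $\varepsilon$. Write $b=b[u]$. Then
\[
\partial_tu_\varepsilon=-\dv(ub)_\varepsilon\quad\text{in }L^2(0,t_2;L^1\cap L^2).
\]
Integration in $x$ shows that the mass is constant. Now multiply by $\Phi'(u_\varepsilon)$, set $r_\varepsilon=u_\varepsilon b_\varepsilon-(ub)_\varepsilon$, and use \eqref{bbound}. This gives
\begin{equation}\label{moll}
\begin{split}
\frac d{dt}\int\Phi(u_\varepsilon)\,dx&=\int\nabla\Psi(u_\varepsilon)\cdot b_\varepsilon\,dx-\int\Phi''(u_\varepsilon)\nabla u_\varepsilon\cdot r_\varepsilon\,dx\\
&=-\E_K\big(u,\eta_\varepsilon*\Psi(u_\varepsilon)\big)-\int\Phi''(u_\varepsilon)\nabla u_\varepsilon\cdot r_\varepsilon\,dx .
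\end{split}
\end{equation}

Since $u$ is bounded and $\Psi$ is locally Lipschitz, we have $\E_J(\eta_\varepsilon*\Psi(u_\varepsilon))\le C\E_J(u)$. Also $\eta_\varepsilon*\Psi(u_\varepsilon)\to\Psi(u)$ in $L^2$, so for a.e.\ $t$ the convergence holds weakly in $H_J$. Hence the first term on the right of \eqref{moll} tends to $-\E_K(u,\Psi(u))$, and it is bounded by $C\E_J(u)$.

To estimate the second term, put $\lambda=1/\varepsilon$ and write
\[
r_\varepsilon(x)=\int\eta_\varepsilon(h)\,u(x-h)\,\big(b_\varepsilon(x)-b(x-h)\big)\,dh .
\]
By \eqref{vel} and the second inequality in \eqref{two},
\[
\|r_\varepsilon\|_2^2\le\|u\|_\infty^2\sup_{|h|\le2\varepsilon}\|b(\cdot+h)-b\|_2^2
\le C\int\min\Big\{1,\frac{|\xi|^2}{\lambda^2}\Big\}\frac{\psi}{|\xi|^2}|\ell|^2\,d\xi\le C\,\frac{\bar\psi(\lambda)}{\lambda^2}\,\E_J(u).
\]
On the other hand, $\|\nabla u_\varepsilon\|_2^2\le C\int\min\{\lambda^2,|\xi|^2\}|\hat u|^2d\xi$. Therefore
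\[
\|\nabla u_\varepsilon\|_2^2\,\|r_\varepsilon\|_2^2\le C\,\E_J(u)\int\bar\psi(\lambda)\min\Big\{1,\frac{|\xi|^2}{\lambda^2}\Big\}|\hat u|^2\,d\xi .
\]
By Lemma \ref{symbol}, the last integrand is at most $C\psi|\hat u|^2$ and tends to $0$ pointwise as $\lambda\to\infty$. So the second term in \eqref{moll} tends to $0$ for a.e.\ $t$, and it too is bounded by $C\E_J(u)$. Since $u_\varepsilon(t)\to u(t)$ in $L^2$ for every $t$, dominated convergence in time gives \eqref{Phi}.

Taking $\Phi(z)=z^2$ shows that $\|u(t)\|_2$ is continuous, and hence $u\in C([0,\infty);L^2)$. As $u\ge0$ and the mass is constant, Scheff\'e's lemma gives continuity in $L^1$.

Finally, take $\Phi''=\zeta$. Then
\[
\Phi(z)=\int_0^\infty\zeta(k)(z-k)_+\,dk,\qquad \Psi(z)=\int_0^\infty k\,\zeta(k)\,\chi_{\{z>k\}}\,dk .
\]
By Tonelli's theorem and \eqref{A2}, $\E_K(u,\Psi(u))=\int_0^\infty k\zeta(k)Q_K(u,k)\,dk$, which proves \eqref{level}. Since $Q_K\ge0$, the function $\Theta_{u(t)}(k)$ is nonincreasing in $t$. The choice $k=\|u_0\|_\infty$ gives the $L^\infty$ bound.
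\end{proof}

\subsection{A maximum principle for the flux}

For a regular kernel $J_0$, a nonnegative $f\in L^1$ and $a\ge0$, define
\[
\F[f](a)=\int_{B^a}\Lc_0f^\sharp\,dx=c_0U_f(a)-\int f^\sharp\,(J_0*\chi_{B^a})\,dx .
\]

\begin{lemma}\label{flux}
Let $f,g\in L^1$ be nonnegative.
\begin{itemize}
\item[(i)] The map $(f,a)\mapsto\F[f](a)$ is continuous, with the $L^1$ topology for $f$.
\item[(ii)] If $K(x,y)\ge J_0(x-y)$, then $Q_K(f,k)\ge\F[f](\mu_f(k))$ for all $k>0$. Equality holds if $K(x,y)=J_0(x-y)$ and $f=f^\sharp$.
\item[(iii)] If $U_f(a)-U_g(a)=d(f,g)$, then $\F[f](a)\ge\F[g](a)$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (i) holds because $f\mapsto\Lc_0f^\sharp$ is continuous in $L^1$.

For (ii), let $E=\{f>k\}$. The integrand defining $Q_K$ is nonnegative, so $Q_K(f,k)\ge Q_{J_0}(f,k)$. By antisymmetry on $E\times E$,
\[
Q_{J_0}(f,k)=\int_E\int J_0(x-y)(f(x)-f(y))\,dy\,dx=c_0U_f(|E|)-\int_EJ_0*f\,dx .
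\]
By \eqref{riesz}, the last integral does not decrease when $E$ and $f$ are replaced by their rearrangements. This proves (ii).

For (iii), note that $w=J_0*\chi_{B^a}$ is radially nonincreasing and compactly supported, with $0\le w\le c_0$. Its superlevel sets are centred balls or are empty. Hence
\[
\int(f^\sharp-g^\sharp)\,w\,dx=\int_0^{c_0}\int_{\{w>\tau\}}(f^\sharp-g^\sharp)\,dx\,d\tau\le c_0\,d(f,g)=c_0\big(U_f(a)-U_g(a)\big).\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{T1}}\label{S3}

The proof has four steps. In the first two we fix a regular kernel $J_0$, construct radial solutions for it, and use them as barriers. In the last two we let $J_0$ increase to $J$.

\medskip
{\bf Step 1.} {\it Radial solutions for a regular kernel.}

Let $f:[0,A]\to[0,\infty)$ be continuous and strictly decreasing, with $f(A)=0$. Let $z_0(x)=f(\omega_N|x|^N)$, extended by zero. We claim that \eqref{Ps}, with kernel $J_0$ and datum $z_0$, has a weak solution $z$ such that each $z(t)$ is continuous, radial, compactly supported and strictly decreasing where it is positive. We also claim that
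\begin{equation}\label{entropy}
\frac d{dt}\int z\log z\,dx=-\E_{J_0}(z).
\end{equation}

Fix $T>0$ and put $L=\|J_0\|_\infty\|z_0\|_1$. Let $\mathcal C$ be the set of continuous functions $G:[0,A]\times[0,T]\to[0,L]$ that are nonincreasing in the first variable. It is complete for the uniform norm. Given $G\in\mathcal C$, let $j$ solve $\partial_tj=c_0f-Gj$ with $j(\cdot,0)=1$, that is,
\begin{equation}\label{jac}
j(\alpha,t)=e^{-\int_0^tG(\alpha,t')\,dt'}+c_0f(\alpha)\int_0^te^{-\int_\tau^tG(\alpha,t')\,dt'}\,d\tau .
\end{equation}
Then $e^{-LT}\le j\le1+c_0f(0)T$. Define $\rho(\alpha,t)\ge0$ and $z$ by
\[
\omega_N\rho(\alpha,t)^N=\int_0^\alpha j(\beta,t)\,d\beta,\qquad z(x,t)=\frac{f(\alpha)}{j(\alpha,t)}\quad\text{if }|x|=\rho(\alpha,t),
\]
and set $z(x,t)=0$ if $|x|\ge\rho(A,t)$. A change of variables gives, for continuous $\varphi$,
\begin{equation}\label{push}
\int\varphi\,z(t)\,dx=\int_0^A\int_{S^{N-1}}\varphi\big(\rho(\alpha,t)\theta\big)\,d\theta\,f(\alpha)\,d\alpha .
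\end{equation}
By \eqref{jac} and the monotonicity of $G$, the quotient $j/f$ is strictly increasing in $\alpha\in[0,A)$. So $z(t)$ has the stated properties, and $J_0*z(t)$ is radially nonincreasing. Therefore
\[
(\mathcal TG)(\alpha,t)=(J_0*z(t))\big(\rho(\alpha,t)e_1\big)=\int_0^A\int_{S^{N-1}}J_0\big(\rho(\alpha,t)e_1-\rho(\beta,t)\theta\big)\,d\theta\,f(\beta)\,d\beta
\]
defines a map $\mathcal T:\mathcal C\to\mathcal C$.

Let $G,\tilde G\in\mathcal C$. By \eqref{jac},
\[
\|j(t)-\tilde j(t)\|_\infty\le C\int_0^t\|G(\tau)-\tilde G(\tau)\|_\infty\,d\tau .
\]
Since $j,\tilde j\ge e^{-LT}$, we have $|\rho-\tilde\rho|(\alpha,t)\le C\alpha^{1/N}\|j(t)-\tilde j(t)\|_\infty$. As $J_0$ is Lipschitz, it follows that
\[
\|\mathcal TG(t)-\mathcal T\tilde G(t)\|_\infty\le C\int_0^t\|G(\tau)-\tilde G(\tau)\|_\infty\,d\tau .
\]
Some iterate of $\mathcal T$ is thus a contraction, and $\mathcal T$ has a unique fixed point. By uniqueness, the fixed points for different $T$ agree, so $z$ is defined for all $t\ge0$.

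At the fixed point, $\partial_tj/j=c_0f/j-G$ is the value of $\Lc_0z(t)$ on the sphere of radius $\rho(\alpha,t)$. Hence
\[
N\omega_N\rho^{N-1}\partial_t\rho=\int_0^\alpha\partial_tj\,d\beta=\int_{B_\rho}\Lc_0z\,dx .
\]
By \eqref{newton}, this says that $\partial_t(\rho\theta)=b[z(t)](\rho\theta)$ for all $\theta\in S^{N-1}$. Differentiating \eqref{push} in time now shows that $z$ is a weak solution. Finally, $\int z\log z\,dx=\int_0^Af\log(f/j)\,d\alpha$, and the derivative of this quantity is
\[
-\int_0^Af\,\frac{\partial_tj}j\,d\alpha=-\int z\,\Lc_0z\,dx .
\]
This is \eqref{entropy}.

\medskip
{\bf Step 2.} {\it The comparison with a regular kernel.}

Let $u$ be a weak solution of \eqref{P}, let $J_0\le J$ be regular, and let $z$ be as in Step 1. We claim that
\begin{equation}\label{regcomp}
d\big(u(t),z(t)\big)\le d(u_0,z_0)\qquad\forall t\ge0 .
\end{equation}
Proposition \ref{chain} applies to $u$, and also to $z$ with the kernel $J_0$. Hence
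\[
w(k,t)=\Theta_{u(t)}(k)-\Theta_{z(t)}(k)
\]
is continuous on $[0,\infty)^2$ and vanishes for large $k$, uniformly in $t$. Moreover, $w(0,t)$ does not depend on $t$.

Suppose that \eqref{regcomp} fails at some time $T$. By \eqref{dual}, for small $\varepsilon>0$ the maximum of $w(k,t)-\varepsilon t$ on $[0,\infty)\times[0,T]$ exceeds $d(u_0,z_0)$. Let $(k_0,t_0)$ be a maximum point. Since $w\le d(u_0,z_0)$ whenever $k=0$ or $t=0$, we have $k_0>0$ and $t_0>0$.

We first use maximality in $k$. The set $\{z(t_0)=k_0\}$ has measure zero, so $\Theta_{z(t_0)}$ is differentiable at $k_0$. Comparing one-sided derivatives, we obtain
\[
|\{u(t_0)\ge k_0\}|\le\mu_{z(t_0)}(k_0)\le|\{u(t_0)>k_0\}| .
\]
These three numbers therefore have a common value $a$, and
\begin{equation}\label{noflat}
|\{u(t_0)=k_0\}|=|\{z(t_0)=k_0\}|=0 .
\end{equation}
For both $u(t_0)$ and $z(t_0)$, the supremum in \eqref{leg} at $k=k_0$ is attained at $a$. Together with \eqref{dual}, this gives
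\[
U_{u(t_0)}(a)-U_{z(t_0)}(a)=w(k_0,t_0)=d\big(u(t_0),z(t_0)\big).
\]
By Lemma \ref{flux}(iii),
\begin{equation}\label{sign}
\F[u(t_0)](a)\ge\F[z(t_0)](a).
\end{equation}

We next use maximality in $t$. Put
\[
H(k,t)=k\Big(\F[z(t)]\big(\mu_{z(t)}(k)\big)-\F[u(t)]\big(\mu_{u(t)}(k)\big)\Big).
\]
By \eqref{noflat} and the continuity of $u$ and $z$ in $L^1$, both $\mu_{u(t)}(k)$ and $\mu_{z(t)}(k)$ tend to $a$ as $(k,t)\to(k_0,t_0)$. Hence $H$ is continuous at $(k_0,t_0)$, by Lemma \ref{flux}(i). By \eqref{sign}, $H(k_0,t_0)\le0$. So there is $\delta\in(0,\min\{k_0,t_0\})$ such that
\[
H(k,t)\le\varepsilon/2\qquad\text{for }|k-k_0|\le\delta,\quad t_0-\delta\le t\le t_0 .
\]
Take a nonnegative $\zeta\in C_c(k_0-\delta,k_0+\delta)$ with integral one. Write \eqref{level} for $u$ and for $z$, subtract, and apply Lemma \ref{flux}(ii). The result is
\[
\int_0^\infty\zeta(k)\big(w(k,t_0)-w(k,t_0-\delta)\big)\,dk\le\frac{\varepsilon\delta}2 .
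\]
Letting $\zeta$ concentrate at $k_0$, we find $w(k_0,t_0)-w(k_0,t_0-\delta)\le\varepsilon\delta/2$. On the other hand, the maximality of $(k_0,t_0)$ makes this difference at least $\varepsilon\delta$. This contradiction proves \eqref{regcomp}.

\medskip
{\bf Step 3.} {\it Uniform estimates for the approximating solutions.}

We may assume $v_0\not\equiv0$, since otherwise $v=0$ has the required property. Write $v_0(x)=v_0^*(\omega_N|x|^N)$ and set
\[
f_n(\alpha)=\Big(1-\frac\alpha n\Big)_+\,n\int_\alpha^{\alpha+1/n}v_0^*(\beta)\,d\beta,\qquad v_{0,n}(x)=f_n(\omega_N|x|^N).
\]
On its support, each $f_n$ satisfies the assumptions of Step 1. Moreover $v_{0,n}\le v_0$, and $v_{0,n}\to v_0$ in $L^1$. Let $J_n\uparrow J$ be regular kernels, with symbols $\psi_n\uparrow\psi$. Let $v_n$ be the solution from Step 1 with kernel $J_n$ and datum $v_{0,n}$, and let $b_n$ be its velocity.

By Proposition \ref{chain}, $v_n(t)$ is bounded in $L^1\cap L^\infty$, uniformly in $n$ and $t$. Since $\psi_n\le\psi$, the constant in \eqref{bbound} can be taken independent of $n$. Thus
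\begin{equation}\label{fluxbound}
\|v_nb_n\|_1\le C\,\E_{J_n}(v_n)^{1/2}.
\end{equation}
Fix $T>0$, and put $Y_n=\int_0^T\E_{J_n}(v_n)\,dt$ and $\varphi(x)=\log(1+|x|^2)$. The gradient of $\varphi$ is bounded and $v_n$ has compact support. So \eqref{fluxbound} gives
\begin{equation}\label{moment}
\int\varphi\,v_n(t)\,dx\le\int\varphi\,v_0\,dx+C(TY_n)^{1/2}\qquad(0\le t\le T).
\end{equation}
We have $y\log y\ge-N\varphi y-e^{-N\varphi}$ for $y\ge0$, and $e^{-N\varphi}$ is integrable. Hence, by \eqref{entropy} and \eqref{moment},
\[
Y_n=\int v_{0,n}\log v_{0,n}\,dx-\int v_n(T)\log v_n(T)\,dx\le C+C(TY_n)^{1/2}.
\]
Therefore $Y_n$ is bounded uniformly in $n$, and so is the left-hand side of \eqref{moment}.

\medskip
{\bf Step 4.} {\it The general kernel.}

For $0\le t\le T$, the functions $v_n(t)$ are radially nonincreasing, uniformly bounded and tight. By Helly's theorem they lie in a fixed compact subset of $L^1$. By \eqref{fluxbound} and the bound on $Y_n$,
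\[
\Big|\int\phi\,\big(v_n(t)-v_n(t')\big)\,dx\Big|\le C\|\nabla\phi\|_\infty|t-t'|^{1/2}\qquad\forall\phi\in C_c^\infty(\R^N).
\]
On a compact subset of $L^1$, convergence in distributions is equivalent to convergence in norm. By the Arzel\`a--Ascoli theorem and a diagonal argument, a subsequence satisfies
\[
v_n\to v\quad\text{in }C([0,T];L^1)\quad\text{for every }T>0 .
\]
The convergence also holds in $C([0,T];L^2)$. The limit is bounded and radially nonincreasing, and $v(0)=v_0$.

We check that $v$ is a weak solution of \eqref{Ps}. The functions $\psi_n^{1/2}\hat v_n$ are bounded in $L^2(\R^N\times(0,T))$ and converge pointwise to $\psi^{1/2}\hat v$. Hence $v\in L^2(0,T;H_J)$, and the convergence holds weakly in $L^2$. For a test function $\phi(x,t)$ vanishing for $t\ge T$, \eqref{vel} gives
\[
\int_0^T\!\!\int v_nb_n\cdot\nabla\phi\,dx\,dt=\int_0^T\!\!\int\big(\psi_n^{1/2}\hat v_n\big)\,\Big(\frac{-i\,\psi_n^{1/2}}{|\xi|^2}\,\xi\cdot\overline{\widehat{v_n\nabla\phi}}\Big)\,d\xi\,dt .
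\]
Now $v_n\nabla\phi\to v\nabla\phi$ in $L^1\cap L^2$, uniformly in $t$. By \eqref{low} and dominated convergence, the second factor on the right converges strongly in $L^2$. So we may pass to the limit in the weak formulation.

The function $v$ has been constructed independently of $K$ and $u$. Since $J_n\le J$, \eqref{regcomp} gives
\[
d\big(u(t),v_n(t)\big)\le d(u_0,v_{0,n})
\]
for every weak solution $u$ of \eqref{P}. As $d$ is continuous on $L^1\times L^1$, letting $n\to\infty$ proves \eqref{contraction}, and hence \eqref{comparison}. \qed

\section{Uniqueness for radially nonincreasing data}\label{S4}

In this section $K(x,y)=J(x-y)$. Define
\[
\mathcal K(x)=\mathcal N(x)\int_{|h|>|x|}J(h)\,dh,\qquad
V(x)=x\cdot\mathcal K(x)=\frac{|x|^{2-N}}{N\omega_N}\int_{|h|>|x|}J(h)\,dh .
\]
Since $N\ge2$, the function $V$ is radially nonincreasing and vanishes at infinity. By \eqref{A1}, it is integrable on $B_1$. Hence
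\[
I(f)=\iint f(x)\,V(x-y)\,f(y)\,dy\,dx\le C\|f\|_1\big(\|f\|_1+\|f\|_\infty\big).
\]

\begin{lemma}\label{virial}
Let $f,g\in L^1\cap L^\infty$ be nonnegative.
\begin{itemize}
\item[(i)] If $f\in H_J$ and $Z\in C_c^\infty(\R^N;\R^N)$, then
\[
\int f\,b[f]\cdot Z\,dx=\frac12\iint f(x)f(y)\,\big(Z(x)-Z(y)\big)\cdot\mathcal K(x-y)\,dy\,dx .
\]
\item[(ii)] If $f\prec g$ and $g=g^\sharp$, then $I(f)\le I(g)$.
\end{itemize}
\end{lemma}

\begin{proof}
For a regular kernel $J_0$, \eqref{newton} gives $c_0\mathcal N-\mathcal N*J_0=\mathcal K$. Hence $b[f]=\mathcal K*f$, and (i) follows because $\mathcal K$ is odd. For a general $J$, take regular kernels $J_n\uparrow J$. By \eqref{vel} and \eqref{low}, the corresponding velocities of $f$ converge to $b[f]$ in $L^2+L^\infty$. On the right-hand side, the integrands are bounded by $\operatorname{Lip}(Z)f(x)f(y)V(x-y)$, so dominated convergence applies.

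For (ii), note that $V*f^\sharp$ and $V*g$ are radially nonincreasing. By \eqref{riesz} and two applications of \eqref{cons},
\[
I(f)\le\int f^\sharp\,(V*f^\sharp)\,dx\le\int g\,(V*f^\sharp)\,dx=\int f^\sharp\,(V*g)\,dx\le I(g).\qedhere
\]
\end{proof}

\noindent{\it Proof of Theorem \ref{T2}.}
Let $u$ be as in the second part of the statement. By Theorem \ref{T1} we have $u(t)\prec v(t)$, and therefore
\[
D(r,t):=\int_{B_r}\big(v(t)-u(t)\big)\,dx\ge\int_{B_r}\big(v(t)-u^\sharp(t)\big)\,dx\ge0 .
\]

{\bf Step 1.} {\it The evolution of the second moment.}

Let $\vartheta$ be a smooth nonincreasing function, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For $n\ge1$ put
\[
\varphi_n(x)=-\int_{|x|}^\infty2r\,\vartheta(r/n)\,dr .
\]
Then $\varphi_n\in C_c^\infty(\R^N)$. The fields $\nabla\varphi_n=2x\,\vartheta(|x|/n)$ are uniformly Lipschitz and converge pointwise to $2x$. Set
\[
I_n(f)=\int f\,b[f]\cdot\nabla\varphi_n\,dx .
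\]
By Lemma \ref{virial}(i) and dominated convergence,
\begin{equation}\label{In}
|I_n(f)|\le C\,I(f),\qquad I_n(f)\to I(f)\quad\text{as }n\to\infty .
\end{equation}
By Fubini's theorem, $\int\varphi_n(u-v)\,dx=\int_0^\infty2r\vartheta(r/n)D(r,t)\,dr$. Testing both equations with $\varphi_n$, we obtain for $t_1<t_2$
\begin{equation}\label{vir}
\int_0^\infty2r\,\vartheta(r/n)D(r,t_2)\,dr=\int_0^\infty2r\,\vartheta(r/n)D(r,t_1)\,dr+\int_{t_1}^{t_2}\big(I_n(u)-I_n(v)\big)\,dt .
\end{equation}
Let $n\to\infty$. We use monotone convergence in the first two integrals and \eqref{In} in the third. By Lemma \ref{virial}(ii),
\[
\mathcal D(t_2)=\mathcal D(t_1)+\int_{t_1}^{t_2}\big(I(u)-I(v)\big)\,dt\le\mathcal D(t_1).
\]

{\bf Step 2.} {\it The case of equality.}

Suppose that $\mathcal D(t)=0$. Since $D(\cdot,t)$ is continuous and nonnegative, it vanishes identically. The superlevel sets of $v(t)$ are centred balls, so at time $t$
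\[
\int uv\,dx=\int_0^\infty\int_{\{v>k\}}u\,dx\,dk=\int_0^\infty\int_{\{v>k\}}v\,dx\,dk=\int v^2\,dx .
\]
By \eqref{cons}, it follows that $\|u-v\|_2^2=\|u\|_2^2-\|v\|_2^2\le0$. Thus $u(t)=v(t)$.

Finally, let $u$ be any weak solution of \eqref{Ps} with datum $v_0$. Then $\mathcal D(0)=0$. By Step 1, $\mathcal D$ vanishes identically, and so $u=v$. \qed

\section{Sharp estimates for the fractional pressure}\label{S5}

Now let $\psi(\xi)=|\xi|^{2\sigma}$, so that $H_J=H^\sigma(\R^N)$. We first check that $\B_M$ is a weak solution of \eqref{CV} for positive times in the sense of Definition \ref{def}.

The function $(R^2-|x|^2)_+^\sigma$ has integral $\iota R^{N+2\sigma}$. By Getoor's formula \cite{Ge} (see also \cite{BIK}), it is the $H^\sigma$ solution, vanishing outside $B_R$, of
\[
(-\Delta)^\sigma(R^2-|x|^2)_+^\sigma=\frac{N\gamma}{N+2\sigma}\qquad\text{in }B_R .
\]
Put $\beta=1/(N+2\sigma)$. The velocity $b[\B_M(t)]$ is a radial field whose divergence in $B_{R(t)}$ is $N\beta/t$. It therefore equals $\beta x/t$ in that ball. Since $\B_M(x,t)=t^{-N\beta}\B_M(xt^{-\beta},1)$, we have
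\[
\partial_t\B_M+\dv(\B_M\,\beta x/t)=0,
\]
as required. By Theorem \ref{T2}, for every $\varepsilon>0$ the function $\B_M(\cdot,\varepsilon+\cdot)$ is the solution $v$ of Theorem \ref{T1} with datum $\B_M(\varepsilon)$.

\medskip
\noindent{\it Proof of Theorem \ref{T3}.}

{\bf Step 1.} {\it The comparison with the Barenblatt solution.}

Fix $0<\tau<t$ and put $a_\varepsilon=|B_{R(\varepsilon)}|$. Let $\varepsilon$ be so small that $a_\varepsilon\|u(\tau)\|_\infty\le M$. By the concavity of $U_{\B_M(\varepsilon)}$,
\begin{equation}\label{start}
U_{\B_M(\varepsilon)}(a)\ge M\min\{1,a/a_\varepsilon\}\ge\min\{M,\,a\|u(\tau)\|_\infty\}\ge U_{u(\tau)}(a)\qquad\forall a\ge0 .
\end{equation}
Thus $u(\tau)\prec\B_M(\varepsilon)$, and Theorem \ref{T1} gives $u(t)\prec\B_M(t-\tau+\varepsilon)$. Letting first $\varepsilon\to0$ and then $\tau\to0$, we obtain $u(t)\prec\B_M(t)$.

The $L^q$ bounds follow from \eqref{cons}. The first bound in \eqref{sharp} is the value of $\B_M(0,t)$. For the second, suppose that $a=|\{u(t)>0\}|$ is finite. Then $M=U_{u(t)}(a)\le U_{\B_M(t)}(a)$, which forces $a\ge|B_{R(t)}|$. This proves (i).

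\medskip
{\bf Step 2.} {\it The uniqueness of the fundamental solution.}

Under the assumptions of (ii), we follow the proof of Theorem \ref{T2} with $v=\B_M$. By Step 1, $D\ge0$, and \eqref{vir} holds for $0<t_1<t_2$. The first term on the right of \eqref{vir} equals $\int\varphi_n(u(t_1)-\B_M(t_1))\,dx$. It tends to $0$ as $t_1\to0$, because both solutions converge to $M\delta_0$.

In the present case $V(x)=C|x|^{2-2\sigma-N}$. By \eqref{In}, Lemma \ref{virial}(ii) and scaling,
\[
|I_n(u(t))|+|I_n(\B_M(t))|\le C\,I(\B_M(t))=C'\,t^{2\beta-1},
\]
and the right-hand side is integrable near $t=0$. We may therefore let $t_1\to0$ and then $n\to\infty$ in \eqref{vir}. This gives
\[
0\le\mathcal D(t_2)=\int_0^{t_2}\big(I(u)-I(\B_M)\big)\,dt\le0 .
\]
By Step 2 in the proof of Theorem \ref{T2}, $u(t_2)=\B_M(t_2)$ for every $t_2>0$. \qed

\begin{remark}
The bounds in Theorem \ref{T3}(i) cannot be improved by restricting to bounded, compactly supported data. To see this, consider $\B_M(\cdot,\varepsilon+\cdot)$ and let $\varepsilon\to0$.
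\end{remark}

\begin{remark}\label{fb}
Let $v$ solve \eqref{CV} with a bounded, radially nonincreasing datum $v_0$ of mass $M>0$, supported in $\overline{B_{r_0}}$. Choose $\tau>0$ such that $|B_{r_0}|\,\|\B_M(\tau)\|_\infty=M$. The argument in \eqref{start} gives $\B_M(\tau)\prec v_0$. By Theorems \ref{T1} and \ref{T3},
\[
\B_M(t+\tau)\prec v(t)\prec\B_M(t)\qquad\forall t>0 .
\]
Hence the radius $r(t)$ of the support of $v(t)$ satisfies $R(t)\le r(t)\le R(t+\tau)$. In particular, $r(t)=R(t)\,(1+O(1/t))$ as $t\to\infty$. The time shifts of $\B_M$ show that this order of the error is optimal.
\end{remark}

\begin{thebibliography}{99}

\bibitem{BLL} A.~L. Bertozzi, T.~Laurent and F.~L\'eger, \emph{Aggregation and spreading via the Newtonian potential: the dynamics of patch solutions}, Math. Models Methods Appl. Sci. 22 (2012), 1140005.

\bibitem{BIK} P.~Biler, C.~Imbert and G.~Karch, \emph{The nonlocal porous medium equation: Barenblatt profiles and other weak solutions}, Arch. Ration. Mech. Anal. 215 (2015), 497--529.

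\bibitem{BKM} P.~Biler, G.~Karch and R.~Monneau, \emph{Nonlinear diffusion of dislocation density and self-similar solutions}, Comm. Math. Phys. 294 (2010), 145--168.

\bibitem{CSV} L.~Caffarelli, F.~Soria and J.~L. V\'azquez, \emph{Regularity of solutions of the fractional porous medium flow}, J. Eur. Math. Soc. 15 (2013), 1701--1746.

\bibitem{CV1} L.~Caffarelli and J.~L. V\'azquez, \emph{Nonlinear porous medium flow with fractional potential pressure}, Arch. Ration. Mech. Anal. 202 (2011), 537--565.

\bibitem{CV2} L.~Caffarelli and J.~L. V\'azquez, \emph{Asymptotic behaviour of a porous medium equation with fractional diffusion}, Discrete Contin. Dyn. Syst. 29 (2011), 1393--1404.

\bibitem{CE} A.~Chodron de Courcel and C.~Elbar, \emph{On a repulsion model with Coulomb interaction and nonlinear mobility}, preprint (2025).

\bibitem{CET} P.~Constantin, W.~E and E.~S. Titi, \emph{Onsager's conjecture on the energy conservation for solutions of Euler's equation}, Comm. Math. Phys. 165 (1994), 207--209.

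\bibitem{DN} J.~I. D\'iaz and T.~Nagai, \emph{Symmetrization in a parabolic-elliptic system related to chemotaxis}, Adv. Math. Sci. Appl. 5 (1995), 659--680.

\bibitem{DL} R.~J. DiPerna and P.-L. Lions, \emph{Ordinary differential equations, transport theory and Sobolev spaces}, Invent. Math. 98 (1989), 511--547.

\bibitem{Du} M.~Duerinckx, \emph{Mean-field limits for some Riesz interaction gradient flows}, SIAM J. Math. Anal. 48 (2016), 2269--2300.

\bibitem{FPV} V.~Ferone, G.~Piscitelli and B.~Volzone, \emph{Symmetrization results for general nonlocal linear elliptic and parabolic problems}, arXiv preprint (November 2023).

\bibitem{FV} V.~Ferone and B.~Volzone, \emph{Symmetrization for fractional elliptic problems: a direct approach}, Arch. Ration. Mech. Anal. 239 (2021), 1733--1770.

\bibitem{GGL} I.~Gallagher, T.~Gallay and P.-L. Lions, \emph{On the uniqueness of the solution of the two-dimensional Navier--Stokes equation with a Dirac mass as initial vorticity}, Math. Nachr. 278 (2005), 1665--1672.

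\bibitem{Ge} R.~K. Getoor, \emph{First passage times for symmetric stable processes in space}, Trans. Amer. Math. Soc. 101 (1961), 75--90.

\bibitem{KY} I.~Kim and Y.~Yao, \emph{The Patlak--Keller--Segel model and its variations: properties of solutions via maximum principle}, SIAM J. Math. Anal. 44 (2012), 568--602.

\bibitem{LL} E.~H. Lieb and M.~Loss, \emph{Analysis}, 2nd ed., Amer. Math. Soc., Providence, RI, 2001.

\bibitem{LMS} S.~Lisini, E.~Mainini and A.~Segatti, \emph{A gradient flow approach to the porous medium equation with fractional pressure}, Arch. Ration. Mech. Anal. 227 (2018), 567--606.

\bibitem{Se} S.~Serfaty, \emph{Mean field limit for Coulomb-type flows}, with an appendix by M.~Duerinckx and S.~Serfaty, Duke Math. J. 169 (2020), 2887--2935.

\bibitem{Ta} G.~Talenti, \emph{Elliptic equations and rearrangements}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) 3 (1976), 697--718.

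\bibitem{Va82} J.~L. V\'azquez, \emph{Sym\'etrisation pour $u_t=\Delta\varphi(u)$ et applications}, C. R. Acad. Sci. Paris S\'er. I Math. 295 (1982), 71--74.

\bibitem{Va05} J.~L. V\'azquez, \emph{Symmetrization and mass comparison for degenerate nonlinear parabolic and related elliptic equations}, Adv. Nonlinear Stud. 5 (2005), 87--131.

\bibitem{VV} J.~L. V\'azquez and B.~Volzone, \emph{Symmetrization for linear and nonlinear fractional parabolic equations of porous medium type}, J. Math. Pures Appl. 101 (2014), 553--582.

\end{thebibliography}

\medskip
\noindent 2020 \textit{Mathematics Subject Classification.} 35B45, 35R11, 35K65, 35A02.

\noindent\textit{Keywords and phrases.} Symmetrization, mass concentration, porous medium equation with fractional pressure, uniqueness, sharp smoothing effect.

\end{document}
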